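\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}}
\newcommand{\bx}{\hfill$\Box$\medskip}

\begin{document}

\noindent{\LARGE\bf Simplicity of the Classical Diffeomorphism Groups in Sobolev Classes}

\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract:} We prove that the compactly supported Sobolev groups of diffeomorphisms, exact volume preserving diffeomorphisms and contact transformations are simple as abstract groups, and so is the Hamiltonian group of a closed manifold. This holds in dimension $d$ in every class $W^{s,p}$ with $1<p<\infty$ and integer $s>d/p+1$, including the order $s=d+1$ which is excluded in Mather's theorem. We contract the Sobolev norm by averaging over conjugates and add up the resulting commutators in disjoint boxes.

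\bigskip
\noindent{\bf Contents:}

1. Introduction

2. Sobolev Diffeomorphism Groups

3. Curves, Fragmentation and Brackets

4. Averaging over Conjugates

5. Commutators near the Identity

6. The Simplicity Theorem and Fourier Integral Operators

\section{Introduction}

Global analysis works with diffeomorphism groups through their Sobolev completions. Ebin and Marsden \cite{EM} and Omori \cite{Om} made manifolds out of the four classical ones, which preserve no structure, a volume form, a symplectic form or a contact structure. Eichhorn and Schmid \cite{ES} carried the contact case over to open manifolds of bounded geometry. Following \cite{ARS}, they used it to construct groups of invertible Fourier integral operators as extensions
\begin{equation}\label{ext}
I\longrightarrow(\Psi DO)_*\longrightarrow(FIO)_*\stackrel{\pi}{\longrightarrow}\mathcal D^s_{\theta,0}\longrightarrow e ,
\end{equation}
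where $\mathcal D^s_{\theta,0}$ is a Sobolev group of contact transformations of the cosphere bundle. The four classical groups are meant to play the role of the simple Lie groups. We ask whether their completions really are simple.

For $C^\infty$ transformations, simplicity was proved by Thurston \cite{Th}, \cite{Ba2}, Banyaga \cite{Ba1} and Rybicki \cite{Ry}. Much less is known in finite regularity. Mather \cite{Ma1} treated $C^r$ diffeomorphisms in dimension $d$ for $r\ne d+1$. His rescaling argument gains nothing at $r=d+1$, and in dimension one he found a group of this order which is not perfect \cite{Ma2}. Tsuboi \cite{Ts} treated $C^r$ contact transformations in dimension $2n+1$ for $r<n+\frac32$. We know of no simplicity theorem for volume preserving or Hamiltonian diffeomorphisms of finite differentiability. Their $C^\infty$ theory rests on a small divisor argument which loses derivatives, and for area preserving homeomorphisms of the disc simplicity is false \cite{CHS}.

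We settle the question for all four geometries, for every $1<p<\infty$ and every integer $s>d/p+1$. In particular no order is exceptional. For instance, the orientation preserving $H^2$ diffeomorphisms of the circle form a simple group, although $2$ is Mather's critical order there. To our knowledge the result is new in all four cases. We obtain nothing about the $C^r$ groups themselves.

The proof has three steps. First we cut a transformation of norm $\eps$ into $N$ factors of norm about $\eps/N$ and conjugate each by a translation. This changes the product only by commutators. For suitable translations the high frequencies of the factors cancel, as in a sum of independent random variables. Secondly, what remains lies near a compact set and can be removed by commutators of smooth flows. Thus a bounded number of commutators reduces the norm by any prescribed factor. Thirdly, we repeat this in boxes shrinking to a point and assemble the infinitely many commutators into finitely many.

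Infinite products with disjoint supports go back to Anderson \cite{An}. They were combined with decay estimates by Fathi \cite{Fa}, Le Roux \cite{LR} and Avila \cite{Av}. Polterovich \cite{Po} averaged over conjugates to reduce Hofer's norm, and our choice of translations is a form of Maurey's empirical method. The passage from commutators to simplicity is the classical one, see \cite{Ep}, \cite{Ba2}.

Section 2 defines the groups and collects the facts which we quote. Section 3 contains the only arguments which depend seriously on the geometry. The averaging is carried out in section 4, and the summation in section 5. In section 6 we prove the main result, theorem 6.1, and apply it to open manifolds and to (\ref{ext}).

\section{Sobolev Diffeomorphism Groups}

Fix $1<p<\infty$ and an integer $s>d/p+1$. On bounded sets, $W^{s,p}$ embeds compactly into $C^1$ and $W^{s-1,p}$ is an algebra. Let $M^d$ be a connected smooth manifold without boundary. We consider four cases. In each of them a {\em potential} $A$ determines a vector field $X_A$.

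\begin{itemize}
\item[(D)] There is no further structure. $A$ is a vector field and $X_A=A$.
\item[(V)] $\omega$ is a volume form, $d\ge3$. $A$ is a $(d-2)$-form and $i_{X_A}\omega=dA$.
\item[(S)] $\omega$ is a symplectic form, $d=2n\ge2$. $A$ is a function and $i_{X_A}\omega=dA$.
\item[(C)] $\theta$ is a contact form, $d=2n+1\ge3$. $A$ is a function, $\theta(X_A)=A$ and $L_{X_A}\theta=\kappa_A\theta$ for a function $\kappa_A$.
\end{itemize}
Potentials are of class $W^{s,p}$ in case (D) and $W^{s+1,p}$ otherwise. A {\em transformation} is a $C^1$ diffeomorphism $f$ of class $W^{s,p}_{loc}$ which preserves the structure. In case (C) this means $f^*\theta=e^{\lambda_f}\theta$ with $\lambda_f\in W^{s,p}_{loc}$, as in \cite{Om} and \cite{ES}.

\st{Definition.} $\mathcal G(M)$ is the group generated by the time one maps of the fields $X_{A_t}$, where $t\mapsto A_t$, $0\le t\le1$, is a continuous curve of potentials supported in a fixed compact set.

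\medskip
In case (S) this is the Hamiltonian group. If $M$ is closed, then in case (D), and for $p=2$ in case (C), it is the identity component of the group of all transformations. Indeed, these groups are manifolds \cite{EM}, \cite{Om}, so their components are connected by $C^1$ curves.

Most of our work takes place on $\R^d$ with the standard forms
\[
dx_1\wedge\dots\wedge dx_d,\qquad \sum dx_i\wedge dy_i,\qquad dz+\tfrac12\sum(x_i\,dy_i-y_i\,dx_i).
\]
In the first three cases put $\tau_a(x)=x+a$ and $\Delta x=x/2$. In case (C) put
\[
\tau_a(x,y,z)=\bigl(x+a',\,y+a'',\,z+a'''-\tfrac12(a'\cdot y-a''\cdot x)\bigr),\qquad
\Delta(x,y,z)=(\tfrac x2,\tfrac y2,\tfrac z4).
\]
The {\em translations} $\tau_a$ are affine, preserve the standard form and act simply transitively. Each $t\mapsto\tau_{ta}$ is a flow whose orbits are straight lines. The {\em dilation} $\Delta$ multiplies the standard form by a constant.

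A {\em box} is a product of bounded open intervals. All boxes below lie in $\Omega_*=(-17,17)^d$. For a box $\Omega$, let $G(\Omega)$ be the group of transformations of $\R^d$ supported in $\overline\Omega$. Let $\mathfrak g(\Omega)$ be the Lie algebra of the $X_A$ with $A$ smooth and compactly supported in $\Omega$. We write $e^Y$ for the time one map of $Y$, and $[f,g]=fgf^{-1}g^{-1}$. An {\em adapted chart} is a diffeomorphism from a neighborhood of $\overline\Omega_*$ into $M$ which pulls the given form back to a constant multiple of the standard one.

Put $U_f=f-\id$ and $V_A=X_A$. In case (C) put instead $U_f=(f-\id,\lambda_f)$ and $V_A=(X_A,\kappa_A)$. These belong to the space $W$ of $W^{s,p}$ functions supported in $\overline\Omega_*$, with values in $\R^d$ or $\R^{d+1}$. We use the norm $\|V\|^p=\sum_{|\alpha|\le s}\|\partial^\alpha V\|_{L^p}^p$ and set $\|f\|=\|U_f\|$. The basic identity is
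\begin{equation}\label{coc}
U_{fg}=U_f\circ g+U_g .
\end{equation}

\st{Lemma 2.1.} {\it The group operations of $G(\Omega_*)$ and the map $(V,f)\mapsto V\circ f$, $V\in W$, are continuous. There are $\eps_0,C_0>0$ with the following properties.

{\bf a.} A map $\id+U$ with $\|U\|\le\eps_0$ is a diffeomorphism. For $\|f\|\le\eps_0$,
\[
\|V\circ f^{\pm1}\|\le C_0\|V\|,\qquad \|V\circ f-V\|\le C_0\|V\|_{C^{s+1}}\|f\|.
\]

{\bf b.} The flow $f_t$ of a continuous curve of potentials $A_t$ consists of transformations, and $t\mapsto U_{f_t}$ is $C^1$ with derivative $V_{A_t}\circ f_t$. Hence $\|f_t\|\le C\sup_t\|A_t\|$ if this supremum is small.}

\medskip\noindent
These are the standard facts on Sobolev diffeomorphisms, see the appendix of \cite{BB}. The second inequality follows from $V\circ f-V=\int_0^1DV(\id+t(f-\id))\,dt\cdot(f-\id)$. \bx

From (\ref{coc}) and induction we obtain
\begin{equation}\label{prod}
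\|f^{-1}\|\le C_0\|f\|,\qquad \|f_m\cdots f_1\|\le C_0\sum\|f_j\| ,
\end{equation}
as long as $\|f\|$, respectively the last right hand side, is at most $\eps_0$. Moreover $U_{gfg^{-1}}=(U_g\circ f-U_g+U_f)\circ g^{-1}$. So for $\|f\|\le\eps_0$,
\begin{equation}\label{conj}
\|e^Yfe^{-Y}\|\le C\|f\| ,
\end{equation}
uniformly for $Y$ in a $C^\infty$ bounded subset of $\mathfrak g(\Omega_*)$.

\st{Lemma 2.2.} {\it For each box $\Omega$ there is a linear operator $T$ from $k$-forms to $(k-1)$-forms, both supported in $\overline\Omega$, which is bounded from $W^{m,p}$ to $W^{m+1,p}$ for all $m\ge0$ and satisfies $\beta=dT\beta+Td\beta$. Here $1\le k\le d$, and for $k=d$ the identity requires $\int\beta=0$.}

\medskip\noindent
This is the Bogovski\u\i\ operator. We refer to \cite{CM}. \bx

\st{Lemma 2.3.} {\it Let $q=\min\{p,2\}$. There is a constant $C_p$ such that for each $V\in W$ some bounded linear functional $\ell_V$ satisfies
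\[
\|V+D\|^q\le\|V\|^q+\ell_V(D)+C_p\|D\|^q\qquad\mbox{for all }D\in W.
\]}
For $p=2$ one expands the square. In general $W$ is isometric to a subspace of an $L^p$ space, and this is the $q$-uniform smoothness of $L^p$, see \cite{Xu}. \bx

Finally we recall the Calabi invariant in case (S). Let $\nu=\sum x_i\,dy_i$. For $f\in G(\Omega_*)$ we have $f^*\nu-\nu=d\sigma_f$ with a unique compactly supported $C^1$ function $\sigma_f$. Put $\Cal f=\int\sigma_f\,dx$. Since $\sigma_{fg}=\sigma_f\circ g+\sigma_g$, this is a homomorphism to $\R$. It satisfies $|\Cal f|\le C\|f\|$ near the identity, and conjugation by $\Delta$ multiplies it by a constant. In the other three cases we put $\Cal=0$.

\section{Curves, Fragmentation and Brackets}

Let $\Omega$ be a box and $W_\Omega\subset W$ the subspace of functions supported in $\overline\Omega$. We describe $G(\Omega)$ near the identity as the zero set of a map $F:W_\Omega\to Z$. This is the method of \cite{EM} and \cite{Om}, with compact supports.

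In case (D) take $Z=0$. In cases (V) and (S) put $F(U)=(\id+U)^*\omega-\omega$. Here $Z$ consists of the closed $W^{s-1,p}$ forms of the degree of $\omega$, supported in $\overline\Omega$, with integral zero if that degree is $d$. In case (C) put $F(f-\id,\lambda)=e^{-\lambda}f^*\theta-\theta$. Here $Z$ consists of the 1-forms $\beta$ supported in $\overline\Omega$ with $\beta,d\beta\in W^{s-1,p}$.

\st{Lemma 3.1.} {\it $F$ is smooth and $DF(0)$ has a bounded right inverse. Every element of $\ker DF(0)$ has the form $V_A$, where $A$ is a potential supported in $\overline\Omega$ which depends linearly and continuously on it.}

\st{Proof.} In case (D) there is nothing to show. In cases (V) and (S), $F$ is a polynomial in $DU$ and $DF(0)X=d\,i_X\omega$. A right inverse is obtained by solving $i_X\omega=T\beta$. For $X$ in the kernel take $A=T(i_X\omega)$.

In case (C) smoothness follows from
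\[
d(e^{-\lambda}f^*\theta)=e^{-\lambda}(f^*d\theta-d\lambda\wedge f^*\theta)
\]
and the algebra property. We have $DF(0)(X,\kappa)=d(\theta(X))+i_Xd\theta-\kappa\theta$. Given $\beta\in Z$, solve
\[
\theta(X)=T\beta,\qquad i_Xd\theta-\kappa\theta=Td\beta .
\]
This is a pointwise invertible linear system whose right hand sides are in $W^{s,p}$. It gives the right inverse. For $(X,\kappa)$ in the kernel take $A=\theta(X)$. Then $dA=\kappa\theta-i_Xd\theta\in W^{s,p}$. \bx

\st{Proposition 3.2.} {\it Every sufficiently small $f\in G(\Omega)$ is joined to the identity by a curve $f_t\in G(\Omega)$ such that $U_{f_t}$ is $C^1$ in $t$ and $\|\frac d{dt}U_{f_t}\|\le C\|f\|$. This curve is the flow of a continuous curve of potentials $A_t$ supported in $\overline\Omega$, with $\|A_t\|\le C\|f\|$.}

\st{Proof.} By the implicit function theorem, $F^{-1}(0)$ is near $0$ the graph of a smooth map over $\ker DF(0)$. Take for $U_{f_t}$ the curve over a straight segment. Differentiating $f_t^*\omega=\omega$, or $f_t^*\theta=e^{\lambda_{f_t}}\theta$, shows that $(\frac d{dt}U_{f_t})\circ f_t^{-1}$ lies in $\ker DF(0)$. Now apply lemmas 2.1 and 3.1. \bx

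In particular, small elements of $G(\Omega_*)$, transported by an adapted chart, belong to $\mathcal G(M)$.

\st{Lemma 3.3.} {\it Let a compact set $K\subset M$ be covered by open sets $O_1,\dots,O_L$, each relatively compact in the image of $\Omega_*$ under an adapted chart. Let $A_t$ be a continuous curve of potentials supported in $K$, with $r=\sup_t\|A_t\|$ sufficiently small. Then its time one map is a product $g_L\cdots g_1$, where $g_j$ is a transformation supported in $O_j$ and $\|g_j\|\le Cr$ in the $j$-th chart.}

\st{Proof.} Choose smooth $\chi_j$ with compact support in $O_j$ and $\sum\chi_j=1$ near $K$. Let $\Phi_j$ be the time one map of $(\chi_1+\dots+\chi_j)A_t$, and put $\Phi_0=\id$ and $g_j=\Phi_j\Phi_{j-1}^{-1}$. A trajectory of the $(j-1)$-th flow which avoids $\operatorname{supp}\chi_j$ is a trajectory of the $j$-th flow. All trajectories have length $O(r)$, so $g_j$ is supported in $O_j$.

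For the same reason $g_j$ is unchanged if we multiply $A_t$ by a cutoff which equals $1$ near $\overline O_j$ and is supported in the image of $\Omega_*$. The estimate then follows from lemma 2.1.b and (\ref{prod}). \bx

The next lemma is classical. We include the short proof.

\st{Lemma 3.4.} {\it Let $A$ be a smooth potential with compact support in a box $\Omega$. In case (S) assume $\int A\,dx=0$. Then $X_A$ is a finite sum of brackets of elements of $\mathfrak g(\Omega)$.}

\st{Proof.} Let $\mathfrak a$ be the space of those $A$ for which the conclusion holds. Let $Y$ be any smooth structure preserving field on $\R^d$. It has a potential, which we may cut off outside a neighborhood of $\operatorname{supp}A$. Hence the natural potential $A^Y$ of $[Y,X_A]$ lies in $\mathfrak a$. Here $A^Y=L_YA$, except that in case (C) $A^Y=YA-\kappa A$ if $L_Y\theta=\kappa\theta$.

The generators of the translations show that all coordinate derivatives $\partial_iA$ lie in $\mathfrak a$. In case (C) we first get $\partial_zA$, and then use $y_i\partial_zA=\partial_z(y_iA)$ and $x_i\partial_zA=\partial_z(x_iA)$. So $\mathfrak a$ contains every potential whose components have integral zero. This settles case (S).

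In the other cases it remains to see that $\int A\,dx$ takes all values on $\mathfrak a$. For the generator $Y$ of the dilations, $\int A^Y$ equals $-(d+1)\int A$ in case (D) and $-(2n+4)\int A$ in case (C). In case (V) the traceless linear fields act on $\int A$ through the representation of $\mathfrak{sl}_d$ on $\Lambda^{d-2}$. This is irreducible and nontrivial since $d\ge3$. \bx

\section{Averaging over Conjugates}

Put $O=(5,16)\times(-1,1)^{d-1}$. Let $B\subset B'\subset B''$ be the cubes with center $(12,0,\dots,0)$ and half sides $\frac18,\frac14,\frac12$. The first coordinate is one which $\Delta$ halves. Then $\overline{B''}$ and $\Delta\overline B$ lie in $O$, and the sets $\Delta^k\overline O$ with $k$ of a fixed parity are pairwise disjoint. The aim of this section is the following contraction step.

\st{Proposition 4.1.} {\it For every $\delta>0$ there are $m$, $C$ and $\eps_1>0$ such that each $f\in G(B)$ with $\|f\|\le\eps_1$ and $\Cal f=0$ can be written as
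\[
f=[a_1,b_1]\cdots[a_m,b_m]\cdot\Delta f'\Delta^{-1},
\]
where $f'\in G(B)$, $\Cal f'=0$, $\|f'\|\le\delta\|f\|$, and $a_i,b_i\in G(O)$ have norm at most $C\|f\|^{1/2}$.}

\medskip
We fix $\eta>0$, to be chosen at the end. We assume that $\eps=\|f\|>0$ is small in terms of $\eta$. The constants in $O(\cdot)$ may depend on $\eta$, while $C,C_1,C_2,\dots$ do not until the end of the proof. None of them depends on $f$.

For $g,h\in G(O)$ we write $g\equiv h$ if $gh^{-1}$ is a product of $O(1)$ commutators of elements of $G(O)$ of norm $O(\sqrt\eps)$. A conjugate of a commutator is the commutator of the conjugates. So by (\ref{prod}), among elements of norm $O(\sqrt\eps)$ we may multiply and chain such relations, and interchange factors, $O(1)$ times. Clearly $g\equiv h$ implies $\Cal g=\Cal h$.

We first show that conjugation by a large element costs only commutators of small ones.

\st{Lemma 4.2.} {\it Let $Y$ range over a fixed $C^\infty$ bounded subset of $\mathfrak g(O)$, and let $h\in G(O)$ have norm $O(\eps)$. Then $e^Yhe^{-Y}\equiv h$.}

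\st{Proof.} Let $k=\lceil\eps^{-1/2}\rceil$, $a=e^{Y/k}$ and $h_j=a^jha^{-j}$. By (\ref{conj}), $\|h_j\|=O(\eps)$ uniformly for $0\le j\le k$. By (\ref{prod}), $H=h_0h_1\cdots h_{k-1}$ has norm $O(\sqrt\eps)$, and so has $a$. Now $Hh_k=h_0\cdot aHa^{-1}$, whence $h_k=H^{-1}h_0\,aHa^{-1}\equiv h_0$. \bx

\st{Lemma 4.3.} {\it There is a compact set $\mathcal K\subset W$, independent of $f$ and $\eta$, such that $f\equiv f^{(1)}$ for some $f^{(1)}\in G(B')$ with
\[
\|f^{(1)}\|\le C_2\eps,\qquad \dist(\eps^{-1}U_{f^{(1)}},\mathcal K)\le2\eta .
\]}

\noindent{\bf Proof.} Choose $r>0$ such that $\tau_a\overline B\subset B'$ for $|a|\le r$, and a smooth probability density $\rho$ supported in $|a|\le r$. Cutting off the potential of the flow $\tau_{ta}$ gives a bounded family $Y_a\in\mathfrak g(O)$ with $e^{Y_a}=\tau_a$ on $\overline B$. For $\varphi\in G(B)$ we thus have
\[
e^{Y_a}\varphi e^{-Y_a}=\tau_a\varphi\tau_a^{-1},\qquad
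U_{\tau_a\varphi\tau_a^{-1}}=R_aU_\varphi,\qquad R_aV:=L_a\cdot V\circ\tau_a^{-1}.
\]
Here $L_a$ is the linear part of $\tau_a$, extended by $1$ on the last component in case (C). The operators $R_a:W_B\to W_{B'}$ are uniformly bounded and strongly continuous in $a$. Their mean $P=\int R_a\,\rho(a)\,da$ has a smooth kernel, as the substitution $a\mapsto\tau_a^{-1}x$ shows. Hence $\|PV\|_{C^{s+1}}\le C\|V\|$, and $P$ is compact.

Let $f_t$ be the curve of proposition 3.2, and let $N$ be an integer. Put $\varphi_j=f_{j/N}f_{(j-1)/N}^{-1}$. By (\ref{coc}),
\[
f=\varphi_N\cdots\varphi_1,\qquad
\|\varphi_j\|=\bigl\|(U_{f_{j/N}}-U_{f_{(j-1)/N}})\circ f_{(j-1)/N}^{-1}\bigr\|\le C_1\eps/N .
\]
For any $a_1,\dots,a_N$ in the ball $|a|\le r$ define
\[
\Phi_0=\id,\qquad \Phi_j=\tau_{a_j}\varphi_j\tau_{a_j}^{-1}\,\Phi_{j-1}\in G(B').
\]
By (\ref{prod}) we have $\|\Phi_j\|\le C_2\eps$. By (\ref{coc}),
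\begin{equation}\label{split}
U_{\Phi_N}=\sum_{j=1}^ND_j(a_j)+\sum_{j=1}^N(PU_{\varphi_j})\circ\Phi_{j-1},\qquad
D_j(a):=\bigl((R_a-P)U_{\varphi_j}\bigr)\circ\Phi_{j-1},
\end{equation}
and $\|D_j(a)\|\le C\eps/N$.

We choose the $a_j$ one after the other. Suppose $a_1,\dots,a_{j-1}$ are chosen. They determine $\Phi_{j-1}$ and $S_{j-1}=\sum_{i<j}D_i(a_i)$. Composition with $\Phi_{j-1}$ is a bounded linear operator, so $\int D_j(a)\rho(a)\,da=0$. Therefore some $a_j$ satisfies $\ell_{S_{j-1}}(D_j(a_j))\le0$. Lemma 2.3 gives $\|S_j\|^q\le\|S_{j-1}\|^q+C(\eps/N)^q$, and so
\[
\|S_N\|\le C\eps N^{\frac1q-1}.
\]
As $q>1$, we can fix $N=O(1)$ such that $\|S_N\|\le\eta\eps$.

By lemma 2.1.a the second sum in (\ref{split}) differs from $P(\sum U_{\varphi_j})$ by at most $C\eps^2\le\eta\eps$. Let $\mathcal K$ be the closure of the image under $P$ of the ball of radius $C_1$ in $W_B$. Then $f^{(1)}=\Phi_N$ satisfies both estimates. Finally $f\equiv f^{(1)}$ by $N$ applications of lemma 4.2. \bx

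\st{Lemma 4.4.} {\it $f^{(1)}\equiv f^{(2)}$ for some $f^{(2)}\in G(B'')$ with $\|f^{(2)}\|\le7C_0\eta\eps$.}

\st{Proof.} Let $\mathcal T_0\subset W$ consist of the $V_A$ for which $X_A$ is a finite sum of brackets in $\mathfrak g(B'')$, and let $\mathcal T$ be its closure.

Consider $g_k\in G(B')$ with $\Cal g_k=0$, $\|g_k\|\le C_2\eps_k$ and $\eps_k\to0$. We claim that any weak limit $V$ of $\eps_k^{-1}U_{g_k}$ lies in $\mathcal T$. From $F(U_{g_k})=0$ we get $DF(0)U_{g_k}=O(\eps_k^2)$. So $DF(0)V=0$, and by lemma 3.1, $V=V_A$ with $A$ supported in $\overline{B'}$. In case (S) the convergence also holds in $C^1$. Hence $\eps_k^{-1}(g_k^*\nu-\nu)$ tends uniformly to $L_V\nu=d(A+\nu(V))$, and
\[
0=\lim\eps_k^{-1}\Cal g_k=\int(A+\nu(V))\,dx=(n+1)\int A\,dx .
\]
Mollifying $A$ and applying lemma 3.4 proves the claim.

The set $\mathcal K'=\{w\in\mathcal K:\dist(w,\mathcal T)\le2\eta\}$ is compact. Choose a finite set $\mathcal F\subset\mathcal T_0$ such that every point of $\mathcal K'$ is within $3\eta$ of $\mathcal F$. Then for all sufficiently small $\eps$,
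\begin{equation}\label{net}
\dist(\eps^{-1}U_{f^{(1)}},\mathcal F)\le6\eta .
\end{equation}
Otherwise there are $g_k$ as above which violate (\ref{net}), and $w_k\in\mathcal K$ with $\|\eps_k^{-1}U_{g_k}-w_k\|\le2\eta$. Along a subsequence, $w_k\to w$ in norm and $\eps_k^{-1}U_{g_k}\to V\in\mathcal T$ weakly. Then $\|V-w\|\le2\eta$, so $w\in\mathcal K'$. Hence $\dist(\eps_k^{-1}U_{g_k},\mathcal F)\le5\eta+o(1)$, a contradiction.

For each $V_A\in\mathcal F$ fix a representation $X_A=\sum[Y_i,Z_i]$ in $\mathfrak g(B'')$. For the element of $\mathcal F$ given by (\ref{net}) put
\[
c=\prod_i\bigl[e^{\sqrt\eps Z_i},e^{\sqrt\eps Y_i}\bigr].
\]
Taylor's formula for smooth flows gives $\|U_c-\eps V_A\|=O(\eps^{3/2})$. In case (C) we apply it to the lifts $(x,t)\mapsto(g(x),t+\lambda_g(x))$. Now $f^{(2)}=f^{(1)}c^{-1}\equiv f^{(1)}$, and $U_{f^{(2)}}=(U_{f^{(1)}}-U_c)\circ c^{-1}$ has norm at most $7C_0\eta\eps$. \bx

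\st{Proof of proposition 4.1.} Each point of $\overline{B''}$ is moved to the center of $\Delta B$ by a translation flow, along a segment in the convex set $O$. We cut off these flows and use compactness. This gives open sets $O_1,\dots,O_L$, relatively compact in $O$ and covering $\overline{B''}$, and $Y_j\in\mathfrak g(O)$ with $e^{Y_j}(O_j)\subset\Delta B$. None of this depends on $\eta$.

By proposition 3.2 and lemma 3.3, $f^{(2)}=g_L\cdots g_1$, where $g_j$ is supported in $O_j$ and $\|g_j\|\le C\eta\eps$. Put
\[
f^{(3)}=(e^{Y_L}g_Le^{-Y_L})\cdots(e^{Y_1}g_1e^{-Y_1})\in G(\Delta B),\qquad f'=\Delta^{-1}f^{(3)}\Delta\in G(B).
\]
Lemma 4.2 gives $f^{(3)}\equiv f^{(2)}\equiv f$, so $\Cal f'=0$. By (\ref{prod}) and (\ref{conj}), $\|f'\|\le C_3\eta\eps$. We choose $\eta=\delta/C_3$. The relation $f\equiv\Delta f'\Delta^{-1}$ is then the assertion. \bx

\section{Commutators near the Identity}

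\noindent{\bf Theorem 5.1.} {\it There are $m$, $C$ and $\eps_*>0$ such that every $f\in G(B)$ with $\|f\|\le\eps_*$ and $\Cal f=0$ is a product of $2m$ commutators of elements of $G(\Omega_*)$ of norm at most $C\|f\|^{1/2}$.}

\st{Proof.} Conjugation by $\Delta$ acts on $U_g$ by a bounded linear operator. So $\|\Delta g\Delta^{-1}\|\le\Lambda\|g\|$ for all $g$, with some $\Lambda\ge1$. Apply proposition 4.1 with $\delta=(2\Lambda)^{-2}$ to $f$, then to $f'$, and so on. Conjugate the $k$-th of these relations, $k\ge0$, by $\Delta^k$. With $\eps=\|f\|$ we obtain
\begin{equation}\label{rel}
f_0=f,\qquad f_k=[a_{k1},b_{k1}]\cdots[a_{km},b_{km}]\cdot f_{k+1}.
\end{equation}
All elements in the $k$-th relation are supported in $\Delta^k\overline O$, and
\[
\|f_k\|\le\Lambda^k\delta^k\eps\le2^{-k}\eps,\qquad
\|a_{ki}\|,\|b_{ki}\|\le C\Lambda^k(\delta^k\eps)^{1/2}=C2^{-k}\sqrt\eps .
\]

Let $k$ run through the integers of one parity, and let $g_k\in G(\Delta^kO)$ have norm at most $C2^{-k}\sqrt\eps$. The supports are disjoint, and $\sum U_{g_k}$ converges in $W$ to a small solution of $F=0$. It defines an element $\prod g_k\in G(\Omega_*)$ of norm at most $2C\sqrt\eps$. This element equals $g_k$ on $\Delta^k\overline O$ and is the identity elsewhere. Therefore such products are multiplied and inverted factor by factor.

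Put $E_0=\prod_{k\ \rm even}f_k$ and $E_1=\prod_{k\ \rm odd}f_k$, and
\[
c_0=\prod_{i=1}^m\Bigl[\prod_{k\ \rm even}a_{ki},\prod_{k\ \rm even}b_{ki}\Bigr],\qquad
c_1=\prod_{i=1}^m\Bigl[\prod_{k\ \rm odd}a_{ki},\prod_{k\ \rm odd}b_{ki}\Bigr].
\]
The relations (\ref{rel}) with even $k$ say that $E_0=c_0E_1$. Those with odd $k$ say that $E_1=c_1f^{-1}E_0$. Hence $f=c_0c_1$. \bx

\section{The Simplicity Theorem and Fourier Integral Operators}

We can now prove our main result.

\st{Theorem 6.1.} {\it Let $M^d$ be connected, $1<p<\infty$, and $s>d/p+1$ an integer. Assume case (D), (V) or (C), or case (S) with $M$ closed. Then every nontrivial group of homeomorphisms of $M$ which is normalized by $\mathcal G(M)$ contains $\mathcal G(M)$. In particular, $\mathcal G(M)$ is a simple group.}

\st{Proof.} Let $\mathcal N$ be such a group. Choose $g\in\mathcal N$ and a nonempty open set $Q$ with $g(Q)\cap Q=\emptyset$. If $a,b\in\mathcal G(M)$ are supported in $Q$, then $ga^{-1}g^{-1}$ commutes with $b$. So $[a,b]=[[a,g],b]\in\mathcal N$. The orbits of $\mathcal G(M)$ are open, hence it acts transitively. Thus every $x\in M$ has a neighborhood $Q_x$ with the same property as $Q$.

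By Darboux's theorem, or its analogue for volume forms, and by a translation and dilations, there is an adapted chart into $Q_x$ which sends the center of $B$ to $x$. Let $B_x$ be the image of $B$. By theorem 5.1 and the remark after proposition 3.2, $\mathcal N$ contains all transformations supported in $B_x$ which, in this chart, are sufficiently small and have $\Cal=0$.

In case (S) we must remove the last condition. The smooth Hamiltonian group of $M$ is simple \cite{Ba1}. It meets $\mathcal N$ in a nontrivial normal subgroup, so it lies in $\mathcal N$. Fix $Y\in\mathfrak g(B)$ with $\Cal e^{tY}=t$. If $f\in G(B)$ is small, then $fe^{-(\Cal f)Y}$ is small and has $\Cal=0$. Hence $f\in\mathcal N$.

So in all cases $\mathcal N$ contains every sufficiently small transformation supported in $B_x$. Now consider a generator of $\mathcal G(M)$, and cover the support of its potentials by finitely many $B_x$. Subdividing $[0,1]$ into $k$ equal parts, we write it as a product of time one maps of potentials of norm $O(1/k)$. For large $k$, lemma 3.3 shows that each of these lies in $\mathcal N$. \bx

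On an open manifold, the completed groups $\mathcal D^{p,s}_0$ and $\mathcal D^s_{\theta,0}$ of \cite{ES} contain elements with noncompact support. The following applies to them and identifies their smallest normal subgroup.

\st{Corollary 6.2.} {\it Under the assumptions of theorem 6.1, let $\mathcal D$ be any group of transformations containing $\mathcal G(M)$. Then $\mathcal G(M)$ is normal in $\mathcal D$ and lies in every nontrivial normal subgroup of $\mathcal D$.}

\st{Proof.} The second assertion is part of theorem 6.1. For the first let $h\in\mathcal D$. As in the last proof, $\mathcal G(M)$ is generated by arbitrarily small transformations $g$ supported in the members of an arbitrarily fine cover. We may assume that $h$ maps the closure of each member into the image of $\Omega_*$ under an adapted chart. By continuity of composition, $hgh^{-1}$ is small in that chart. So it lies in $\mathcal G(M)$ by proposition 3.2. \bx

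Finally let $M$ be the cosphere bundle of a connected manifold $X$ of dimension at least two, and let $p=2$. Consider a group of Fourier integral operators as in (\ref{ext}), constructed in \cite{ARS} for closed $X$ and in \cite{ES} for open $X$. We take it over the identity component of the contact group.

\st{Corollary 6.3.} {\it Let $\mathcal N$ be a normal subgroup of $(FIO)_*$ which does not consist of pseudodifferential operators. Then every element of $\mathcal G(M)$ is the contact transformation of an operator in $\mathcal N$. If $X$ is closed, $(\Psi DO)_*$ is a maximal normal subgroup of $(FIO)_*$.}

\st{Proof.} Apply theorem 6.1 to $\pi(\mathcal N)$. For closed $X$ we have $\mathcal G(M)=\mathcal D^s_{\theta,0}$. \bx

\st{Remarks.}

\noindent 1. For $s\ge2$, a flow with potentials of class $C^{s+1}$ belongs to $\mathcal G(M)$ for every $p>d$. So in the cases of theorem 6.1 its time one map is a product of commutators of structure preserving diffeomorphisms of class $C^{s-1,\alpha}$, for any $\alpha<1$.

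\noindent 2. The gain $N^{1/q-1}$ in lemma 4.3 has no counterpart in $L^1$ or in the supremum norm. This agrees with the non-perfect group of \cite{Ma2}, whose elements have a measure as second derivative. It is also the reason why our method does not decide Mather's problem for $C^{d+1}$.

\end{document}
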